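\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\id}{{\rm id}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The Gromov--Yomdin theorem in Fujiki's class $\cC$]{K\"ahler cycles and the Gromov--Yomdin theorem in Fujiki's class $\cC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Gromov--Yomdin theorem from compact K\"ahler manifolds to Fujiki's class $\cC$. If a compact complex space is the holomorphic image of a compact K\"ahler manifold, then the topological entropy of any of its holomorphic self-maps equals the logarithm of the spectral radius of the induced map on homology. The space may be singular or reducible, and the map need not be invertible. In particular the formula holds on all Moishezon manifolds.
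\end{abstract}
\maketitle

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

This paper has two aims. The first is to show that, on a space of Fujiki's class $\cC$, the integral of a non-closed form $\alpha$ over a homologically trivial cycle of a suitable kind is controlled by the mass of $dd^c\alpha$. The second is to deduce from this that the entropy of holomorphic maps of such spaces is computed by homology.

A compact complex space is of {\it class $\cC$} if it is the image of a compact K\"ahler manifold under a holomorphic map (Fujiki \cite{Fujiki1}). Examples are the manifolds bimeromorphic to compact K\"ahler manifolds, the Moishezon spaces and the complete complex varieties. For a self-map $f$ of $X$ we write $\htop(f)$ for its topological entropy, $s(n,\varepsilon)$ for the largest cardinality of an $(n,\varepsilon)$-separated set, and $\rho(f)$ for the spectral radius of $f_*$ on $H_*(X,\RR)$.

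\begin{theorem}\label{th: main} {\bf The Gromov--Yomdin theorem in class $\cC$.}
Let $X$ be a nonempty compact complex space of class $\cC$ and let $f:X\to X$ be a holomorphic map.
\begin{enumerate}
\item $\htop(f)=\log\rho(f)$.
\item There is an integer $N$, and for every $\varepsilon>0$ a constant $C_\varepsilon$, such that
$$s(n,\varepsilon)\leq C_\varepsilon\, n^N\rho(f)^n\qquad\mbox{for all } n\geq 1.$$
\item The spectral radius $\rho(f)$ is attained on $H_{2p}(X,\RR)$ for some $p$.
\end{enumerate}
\end{theorem}

For compact K\"ahler manifolds the inequality $\htop(f)\leq\log\rho(f)$ was proved by Gromov in 1977 \cite{Gromov1}; see also Friedland \cite{Friedland}. The opposite inequality was proved by Yomdin \cite{Yomdin} for all $C^\infty$ maps of compact manifolds. Gromov's inequality is false for general compact complex manifolds (see Example \ref{ex: suspension}). This raises the problem of whether it really needs a K\"ahler metric, or only a K\"ahler manifold in the bimeromorphic class. To our knowledge this was open even for Moishezon manifolds.

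Several results come close to the problem. Dinh and Sibony \cite{DS1}, \cite{DS2} bounded the entropy of a dominant meromorphic self-map of a compact K\"ahler manifold in terms of its dynamical degrees. Vu \cite{Vu} obtained bounds of this kind on non-K\"ahler manifolds carrying special Hermitian metrics. The dynamical degrees are defined by a limit rather than by a linear map, and for meromorphic maps the bound can be strict (Guedj \cite{Guedj}). Jia and Meng \cite{JM} showed that the automorphisms of a manifold of class $\cC$ which fix a big class lift to a K\"ahler model. Recently Bakhtary \cite{Bakhtary} lifted the full automorphism group of a smooth complete algebraic variety to a projective model. Our proof does not lift $f$ to any model. We compare the two methods in Section \ref{se: comparison}.

The new part of Theorem \ref{th: main} is the upper bound. On a manifold the lower bound is Yomdin's theorem, and on a singular space it follows in a routine way from his local estimate.

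All complex spaces in this paper are reduced and Hausdorff. A compact K\"ahler manifold may have several connected components, of different dimensions. Homology and cohomology have real coefficients.

\section{Main ideas}

\subsection{Gromov's argument}
Let $h$ be a Hermitian form on a compact complex manifold $X$ of dimension $k$. By Lelong's inequality, $s(n,\varepsilon)$ is at most a constant times the volume
$$\int_X\bigl(h+f^*h+\ldots+(f^{n-1})^*h\bigr)^k$$
of the space of orbits of length $n$. This volume is a sum of $n^k$ integrals of {\it monomials}
$$(f^{i_1})^*h\wedge\ldots\wedge(f^{i_k})^*h.$$
If $h$ is closed, these integrals are intersection numbers, and linear algebra gives the required bound.

\subsection{What fails without a K\"ahler form}
In both examples below $E$ is an elliptic curve, $A=E\times E$, and $\phi$ is the automorphism of $A$ given by a matrix in ${\rm SL}_2(\ZZ)$ with an eigenvalue $\lambda>1$. Its entropy is $\log\lambda^2$.

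\begin{example}\label{ex: suspension}
The following construction is well known. Let $X$ be the quotient of $\CC\times A$ by the group generated by $(z,a)\mapsto(z+1,\phi(a))$ and $(z,a)\mapsto(z+i,a)$. The automorphism $f(z,a)=(z+1,a)$ is homotopic to the identity, so $\rho(f)=1$. It acts as $\phi^{-1}$ on every fiber $A$, so its entropy is positive.
\end{example}

\begin{example}\label{ex: pinched}
Let $X$ be obtained from $A\times\PP^1$ by identifying $(a,0)$ with $(\phi(a),\infty)$ for all $a\in A$. This space is of class $\cC$, and $\phi\times\id$ induces an automorphism $f$ of $X$. Let $C$ be the curve $E\times\{0\}$ in a fiber $A$. The curves $f^n(C)$ are all homologous in $X$, while their areas grow like $\lambda^{2n}$. Thus $H_2(X)$ does not control the growth of curves. The eigenvalue $\lambda^2$ appears one dimension higher, on the subspace $H_2(A)\otimes[\PP^1]$ of $H_4(X)$.
\end{example}

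The second example shows the general pattern. In class $\cC$, growth in dimension $p$ which is invisible in homology is bounded by growth in dimension $p+1$.

\subsection{Sketch of proof}
A {\it K\"ahler cycle} on $X$ is the direct image of a smooth closed form on a compact K\"ahler manifold mapping to $X$. In Section \ref{se: cycles} we prove that if a K\"ahler cycle is homologous to zero, then its value on a form $\alpha$ is bounded, up to a logarithmic factor, by the mass of $dd^c\alpha$ on one auxiliary K\"ahler manifold. The proof uses the blow-up of a graph, the Poincar\'e--Lelong formula and Deligne's cohomological descent.

Choose K\"ahler cycles whose classes form a basis of the space of all such classes. Then $f_*$ acts on these cycles by a matrix, up to errors of the above kind. If $\alpha$ is a monomial with $p$ factors, then $dd^c\alpha$ is bounded by monomials with $p+1$ factors, in which one factor of $\alpha$ is repeated. No new exponent $i_j$ appears. In Section \ref{se: growth} we therefore estimate all monomials by ascending induction on the number of distinct exponents and descending induction on $p$. Gromov's argument then applies.

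Two of the ingredients are borrowed. The fact that pull-backs of a non-closed form under high iterates are almost closed is familiar from the construction of Green currents; see for instance Bedford and Smillie \cite{BS}. The use of a logarithmic potential on a blow-up follows the construction of Green forms by Gillet and Soul\'e \cite{GS}.

\section{Preliminaries}

\subsection{Basic notation and terminology}
From now on $X$ is a nonempty compact complex space of class $\cC$ and $f:X\to X$ is holomorphic. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

A smooth form on $X$ is locally the restriction of a smooth form under a local embedding of $X$ into some $\CC^e$. Such forms can be pulled back by holomorphic maps, compatibly with $\partial$ and $\bar\partial$ (see \cite[\S 1]{Demailly1}). The forms of type $(p,p)$ with $p>\dim X$ are zero.

By a {\it K\"ahler manifold over $X$} we mean a pair $(W,g)$, where $W$ is a compact K\"ahler manifold and $g:W\to X$ is holomorphic. Every such $W$ is given a K\"ahler form $\omega$. For a form $\Theta$ on $W$ we denote by $|\Theta|$ its pointwise norm, and by $\|\Theta\|_1$ and $\|\Theta\|_\infty$ the integral and the maximum of $|\Theta|$. If $W$ is connected of dimension $m\geq p$, and $\Theta$ is a product of $p$ semipositive $(1,1)$-forms, then
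\begin{equation}\label{eq: trace}
C^{-1}|\Theta|\,\omega^m\leq\Theta\wedge\omega^{m-p}\leq C|\Theta|\,\omega^m,
\end{equation}
where $C$ depends only on $m$.

We shall use the $dd^c$-lemma: an exact real $(q,q)$-form on a compact K\"ahler manifold is of the form $dd^cv$ with $v$ smooth. The blow-up of a compact K\"ahler manifold at a smooth center is K\"ahler. By embedded resolution of singularities \cite{Hironaka}, \cite{BM}, every closed analytic subset of a compact K\"ahler manifold is therefore of class $\cC$.

\subsection{Hermitian forms}\label{se: hermitian}
Let $B(r)\subset\CC^e$ be the ball of radius $r$ centered at $0$, and let $\kappa=\frac i2\sum dz_j\wedge d\bar z_j$. Fix finitely many open sets $U_a\subset X$ and closed embeddings $z^a:U_a\to B(3)$ such that the preimages of $B(1)$ cover $X$. Fix a smooth function $\chi\geq0$ with compact support in $B(3)$ which equals $1$ on $B(2)$, and set
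$$h:=\sum_a(z^a)^*(\chi\kappa).$$
Then $h\geq(z^a)^*\kappa$ on the preimage of $B(2)$. The maps $z^b$ extend locally to the ambient space of any other chart. Hence $h$ is locally the restriction of a smooth strictly positive $(1,1)$-form.

The map $f$ also extends locally to the ambient spaces. By compactness there is $L\geq1$ such that
\begin{equation}\label{eq: Lipschitz}
g^*f^*h\leq L\,g^*h\qquad\mbox{for every K\"ahler manifold $(W,g)$ over $X$.}
\end{equation}

\begin{lemma}\label{le: ddc}
Let $g_1,\ldots,g_p:W\to X$ be holomorphic maps from a compact K\"ahler manifold. Put $h_j=g_j^*h$ and $\Theta=h_1\wedge\ldots\wedge h_p$. Then
$$|dd^c\Theta|\leq C\sum_{j=1}^p|h_j\wedge\Theta|$$
at every point of $W$, where $C$ does not depend on the maps $g_j$.
\end{lemma}

\noindent{\bf Proof.} We may assume that $W$ is connected of dimension $m\geq p+1$. Cover $X$ by finitely many embedded open sets, on each of which $h$ is the restriction of a form $\tilde h\geq c\kappa$ whose coefficients are bounded in the $C^2$-norm, with $c>0$. Near a given point of $W$ each $g_j$ takes values in one of these sets. Let $\ell_{j1},\ell_{j2},\ldots$ be the differentials of the coordinates of $g_j$. Then $i\ell_{j\mu}\wedge\bar\ell_{j\mu}\leq Ch_j$.

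Call a $(p+1,0)$-form {\it elementary of index $j$} if it equals
$$\ell_{j\nu}\wedge\ell_{1\mu_1}\wedge\ldots\wedge\ell_{p\mu_p}$$
for some $\nu,\mu_1,\ldots,\mu_p$. By the Leibniz rule, $dd^c\Theta$ is a sum of a bounded number of terms $b\,\psi\wedge\overline{\psi'}$, where $\psi,\psi'$ are elementary and the functions $b$ are bounded independently of the $g_j$. We have $|\psi\wedge\overline{\psi'}|\leq C(|\psi|^2+|\psi'|^2)$.

Let $\psi$ be elementary of index $j$. Then $|\psi|^2\omega^m$ is a constant multiple of the product of $\omega^{m-p-1}$ and of the forms $i\ell\wedge\bar\ell$, where $\ell$ runs over the factors of $\psi$. A product of semipositive $(1,1)$-forms is monotone in each factor. Thus
$$|\psi|^2\omega^m\leq C\,h_j\wedge\Theta\wedge\omega^{m-p-1},$$
and the lemma follows from (\ref{eq: trace}). \qed

\subsection{Cohomological descent}
Part (1) of the next lemma is due to Deligne \cite[8.2.5]{Deligne} for algebraic varieties. His proof works in class $\cC$ (compare \cite{Fujiki2}), and we recall it.

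\begin{lemma}\label{le: descent}
Let $(W,g)$ be a K\"ahler manifold over $X$ such that $g$ is surjective.
\begin{enumerate}
\item There exist a compact K\"ahler manifold $V$ and holomorphic maps $u_1,u_2:V\to W$ with $gu_1=gu_2$, such that for every $k$ the sequence
$$H_k(V)\xrightarrow{\ u_{1*}-u_{2*}\ }H_k(W)\xrightarrow{\ g_*\ }H_k(X)$$
is exact.
\item Every class in $H_k(X)$ is represented by a cycle $g_*c$, where $c$ is a smooth singular chain in $W$, not necessarily closed.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} We construct a proper hypercovering $W_\bullet\to X$ with $W_0=W$ by the inductive procedure of \cite[6.2.5]{Deligne}. At each step one has to cover a closed analytic subset of a finite product of the manifolds constructed before. Hence all $W_a$ can be taken to be compact K\"ahler manifolds.

By cohomological descent \cite[5.3.5]{Deligne}, the pull-back identifies $H^*(X)$ with the cohomology of $W_\bullet$. The latter is computed by the double complex of smooth forms $A^b(W_a)$. We obtain a spectral sequence
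$$E_1^{a,b}=H^b(W_a)\Longrightarrow H^{a+b}(X).$$
On a compact K\"ahler manifold the maps of complexes
$$(A^*,d)\longleftarrow(\ker d^c,d)\longrightarrow(\ker d^c/\operatorname{im}d^c,0)$$
are quasi-isomorphisms \cite[\S 6]{DGMS}, and they commute with holomorphic pull-backs. So the spectral sequence degenerates at $E_2$. In particular the image of $H^k(X)$ in $H^k(W)$ is $E_2^{0,k}=\ker(u_1^*-u_2^*)$, where $u_1,u_2:W_1\to W_0$ are the face maps. Passing to dual spaces gives (1) with $V=W_1$.

For (2) consider the total complex of smooth singular chains on $W_\bullet$. Its augmentation to the singular chain complex of $X$ is $g_*$ on the chains of $W_0$ and zero on the chains of $W_a$ for $a>0$. Since $X$ is triangulable, its sheaf cohomology agrees with its singular cohomology. The dual of the augmentation induces the descent isomorphism, so the augmentation is a quasi-isomorphism. \qed

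\section{K\"ahler cycles}\label{se: cycles}

\subsection{Definition of a K\"ahler cycle}

\begin{definition}
A {\it K\"ahler cycle of dimension $p$} on $X$ is a triple $T=(W,g,\beta)$. Here $(W,g)$ is a K\"ahler manifold over $X$, and $\beta$ is a smooth closed real form on $W$ which has type $(m-p,m-p)$ on each component of dimension $m$. For a smooth $(p,p)$-form $\alpha$ on $X$ set
$$\langle T,\alpha\rangle:=\int_Wg^*\alpha\wedge\beta.$$
The {\it class} $[T]\in H_{2p}(X)$ is the image under $g_*$ of the Poincar\'e dual of $\beta$.
\end{definition}

No positivity is required of $\beta$. We form real linear combinations of K\"ahler cycles by taking disjoint unions and rescaling the forms. The direct image of $T$ under a holomorphic map $u$ is $u_*T:=(W,ug,\beta)$. It satisfies $\langle u_*T,\alpha\rangle=\langle T,u^*\alpha\rangle$ and $[u_*T]=u_*[T]$.

\begin{definition}\label{de: negligible}
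A linear functional $\Lambda$ on the smooth $(p,p)$-forms of $X$ is {\it negligible} if there exist a K\"ahler manifold $(W',g')$ over $X$ and a constant $C$ such that
$$|\Lambda(\alpha)|\leq C\bigl(t\,\|dd^cg'^*\alpha\|_1+e^{-t}\|dd^cg'^*\alpha\|_\infty\bigr)$$
for all $\alpha$ and all $t\geq1$. For K\"ahler cycles $T,T'$ we write $T\sim T'$ if the functional $\langle T-T',\cdot\rangle$ is negligible.
\end{definition}

The negligible functionals form a vector space, since $W'$ may be disconnected. The relation $\sim$ is preserved by direct images. Both definitions apply in particular when $X$ is itself a compact K\"ahler manifold.

\begin{lemma}\label{le: exact}
Let $(W,\id,\beta)$ be a K\"ahler cycle on a compact K\"ahler manifold $W$, with $\beta$ exact. Then $(W,\id,\beta)\sim0$.
\end{lemma}

\noindent{\bf Proof.} Write $\beta=dd^cv$. Then $\int_W\alpha\wedge\beta=\int_Wdd^c\alpha\wedge v$, and $v$ is bounded. \qed

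\begin{lemma}\label{le: log}
Let $D$ be a smooth divisor on a compact K\"ahler manifold $Q$. Let $s$ be the canonical section of ${\mathcal O}(D)$, choose a metric with $|s|\leq1$, and put $\varphi=\log|s|^2$. Then there is $C$ such that
$$\|\varphi\,\Theta\|_1\leq C\bigl(t\,\|\Theta\|_1+e^{-t}\|\Theta\|_\infty\bigr)$$
for all continuous forms $\Theta$ and all $t\geq1$.
\end{lemma}

\noindent{\bf Proof.} If $x>4t$, then $x\leq4e^{x/4}\leq4e^{-t}e^{x/2}$. Hence $|\varphi|\leq4t+4e^{-t}|s|^{-1}$ outside $D$. The function $|s|^{-1}$ is integrable. \qed

\subsection{Direct images and the blow-up of a graph}
The direct image of a smooth form is in general only a current. The next lemma replaces it with a smooth form, at the cost of a negligible error.

\begin{lemma}\label{le: image}
Let $T=(V,u,\beta)$ be a K\"ahler cycle of dimension $p$ on a compact K\"ahler manifold $W$. Then there is a K\"ahler cycle $T'=(W,\id,\gamma)$ such that $T\sim T'$ and $[T]=[T']$.
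\end{lemma}

\noindent{\bf Proof.} We may assume that $V$ and $W$ are connected and that $c:=\dim W\geq1$. Let $\Gamma\subset P:=V\times W$ be the graph of $u$. It is a submanifold of codimension $c$. Let $Q\to P$ be the blow-up of $\Gamma$ and let $D$ be the exceptional divisor. (If $c=1$, then $Q=P$ and $D=\Gamma$.) We use the same letter for a form on $V$, $W$ or $P$ and for its pull-backs to $P$ and $Q$.

Let $\varphi$ be as in Lemma \ref{le: log}. By the Poincar\'e--Lelong formula
$$dd^c\varphi=[D]+\xi,$$
where $\xi$ is a smooth closed real $(1,1)$-form representing $c_1({\mathcal O}(-D))$. On the fibers $\PP^{c-1}$ of $D\to\Gamma$ it represents the hyperplane class.

Let $1\leq j\leq c$, and let $\zeta$ be a closed real form on $V$ of type $(q,q)$, where $q=\dim Q-p-j$. For any smooth $(p,p)$-form $\alpha$ on $W$ we get
\begin{equation}\label{eq: PL}
\int_Q\alpha\wedge\zeta\wedge\xi^j=\int_Q\varphi\,dd^c\alpha\wedge\zeta\wedge\xi^{j-1}-\int_D\alpha\wedge\zeta\wedge\xi^{j-1}.
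\end{equation}
By Lemma \ref{le: log} the first term on the right is a negligible functional of $\alpha$. In the second term, the restriction of $\alpha\wedge\zeta$ to $D$ is pulled back from $\Gamma$. We integrate along the fibers of $D\to\Gamma$. The integral over $D$ is then $0$ if $j<c$, and it is $\int_Vu^*\alpha\wedge\zeta$ if $j=c$.

The projection $\Gamma\to V$ is an isomorphism, so every cohomology class of $\Gamma$ is the restriction of a class pulled back from $V$. By the formula for the Hodge structure of a blow-up \cite[Theorem 7.31]{Voisin} and the $dd^c$-lemma, we can write
$$-\beta\wedge\xi^c=\gamma'+\sum_{j=1}^{c-1}\zeta_j\wedge\xi^j+dd^cv.$$
Here $\gamma'$ is a closed real form on $P$, the $\zeta_j$ are closed real forms on $V$, the form $v$ is smooth on $Q$, and all terms have the same type as the left side.

Multiply this equality by $\alpha$ and integrate over $Q$. By (\ref{eq: PL}) with $j=c$, the left side gives $\langle T,\alpha\rangle$ up to a negligible functional. By (\ref{eq: PL}) with $j<c$, the terms $\zeta_j\wedge\xi^j$ give negligible functionals. So does $dd^cv$, after integration by parts. Therefore
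$$\alpha\longmapsto\langle T,\alpha\rangle-\int_P\alpha\wedge\gamma'$$
is negligible. Let $\gamma$ be the integral of $\gamma'$ along the fibers of $P\to W$. Then $T\sim T':=(W,\id,\gamma)$.

A closed $(p,p)$-form is $dd^c$-closed, so $T$ and $T'$ take the same value on it. By the Hodge decomposition on $W$, this gives $[T]=[T']$. \qed

\subsection{Homologically trivial K\"ahler cycles}

\begin{proposition}\label{pr: trivial}
Let $T$ be a K\"ahler cycle of dimension $p$ on $X$. If $[T]=0$ in $H_{2p}(X)$, then $T\sim0$.
\end{proposition}

\noindent{\bf Proof.} Write $T=(W,g,\beta)$. Since $X$ is of class $\cC$, we can make $g$ surjective by adding to $W$ some components on which $\beta=0$. Let $u_1,u_2:V\to W$ be as in Lemma \ref{le: descent}(1). The Poincar\'e dual of $\beta$ lies in the kernel of $g_*$. Hence it equals $u_{1*}y-u_{2*}y$ for some $y\in H_{2p}(V)$.

The maps $u_{j*}$ respect the Hodge decompositions. Replacing $y$ with one of its Hodge components, we may assume that $y$ is the class of a K\"ahler cycle $(V,\id,\delta)$ of dimension $p$. By Lemma \ref{le: image} there are closed forms $\gamma_1,\gamma_2$ on $W$ such that $(V,u_j,\delta)\sim(W,\id,\gamma_j)$, and such that $\beta-\gamma_1+\gamma_2$ is exact. By Lemma \ref{le: exact},
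$$(W,\id,\beta)\sim(V,u_1,\delta)-(V,u_2,\delta)\qquad\mbox{on } W.$$
Now apply $g_*$. The left side becomes $T$. The right side becomes the zero functional, because $gu_1=gu_2$. \qed

\begin{remark}
This is where the surjection from a K\"ahler manifold is essential. In Example \ref{ex: suspension}, the difference of a curve class in a fiber and its image under $\phi$ gives a K\"ahler cycle which is homologous to zero. The argument of the next section shows that such cycles cannot all be negligible.
\end{remark}

\section{Growth of monomials}\label{se: growth}

\subsection{Monomials}
Let $K_p\subset H_{2p}(X)$ be the space of classes of K\"ahler cycles of dimension $p$. It is invariant under $f_*$. Denote by $\varrho$ the spectral radius of $f_*$ on $\bigoplus_pK_p$. Since $K_0=H_0(X)$, we have
$$1\leq\varrho\leq\rho(f).$$

\begin{definition}
For a sequence $I=(i_1,\ldots,i_p)$ of nonnegative integers set
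$$h_I:=(f^{i_1})^*h\wedge\ldots\wedge(f^{i_p})^*h.$$
We call $p$ the {\it length} of $I$ and $|I|:=\max_ji_j$ its {\it height}. The {\it width} of $I$ is the number of its distinct entries. The empty sequence has height $0$ and width $0$, and $h_\emptyset=1$.
\end{definition}

Write $I+k$ for the sequence $(i_1+k,\ldots,i_p+k)$. Then $(f^k)^*h_I=h_{I+k}$.

\subsection{The main estimate}

\begin{proposition}\label{pr: growth}
For every $p\geq0$ and every K\"ahler manifold $(W,g)$ over $X$ there are constants $C$ and $N$ such that
\begin{equation}\label{eq: growth}
\|g^*h_I\|_1\leq C(1+|I|)^N\varrho^{|I|}
\end{equation}
for all sequences $I$ of length $p$.
\end{proposition}

\noindent{\bf Proof.} Let $A(r,p)$ be the following statement: for every $(W,g)$ there are $C$ and $N$ such that (\ref{eq: growth}) holds for all $I$ of length $p$ and width at most $r$. We have to prove $A(p,p)$.

The statement $A(r,p)$ is trivial if $r=0$, if $p=0$, or if $p>\dim X$. We use ascending induction on $r$ and, for fixed $r$, descending induction on $p$. So let $r,p\geq1$. Assume $A(r,p+1)$, and assume $A(r-1,q)$ for all $q$. Below, the constants $C$ and $N$ may increase from line to line, but they never depend on the sequence.

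\smallskip
\noindent{\bf Step 1}. {\it For every negligible functional $\Lambda$ on $(p,p)$-forms there are $C$ and $N$ such that
\begin{equation}\label{eq: error}
|\Lambda(h_I)|\leq C(1+|I|)^N\varrho^{|I|}
\end{equation}
for all $I$ of length $p$ and width at most $r$.}

Let $(W',g')$ be as in Definition \ref{de: negligible}. By Lemma \ref{le: ddc},
$$|dd^cg'^*h_I|\leq C\sum_{j=1}^p|g'^*h_{I_j}|,\qquad\mbox{where } I_j:=(i_j,i_1,\ldots,i_p).$$
The sequences $I_j$ have length $p+1$, and they have the same width and height as $I$. From $A(r,p+1)$ and from (\ref{eq: Lipschitz}) we get
$$\|dd^cg'^*h_I\|_1\leq C(1+|I|)^N\varrho^{|I|},\qquad\|dd^cg'^*h_I\|_\infty\leq CL^{(p+1)|I|}.$$
Taking $t=1+(p+1)|I|\log L$ in Definition \ref{de: negligible} gives (\ref{eq: error}).

\smallskip
\noindent{\bf Step 2}. {\it The recursion.}

Fix $(W,g)$. We may assume that $W$ is connected of dimension $m\geq p$. Put $T_0:=(W,g,\omega^{m-p})$. Choose K\"ahler cycles $T_a=(W_a,g_a,\beta_a)$, $a=1,\ldots,l$, whose classes form a basis of $K_p$. By Proposition \ref{pr: trivial} there are equalities of functionals
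\begin{equation}\label{eq: matrix}
T_0=\sum_{b=1}^lc_bT_b+\Lambda_0,\qquad f_*T_a=\sum_{b=1}^lM_{ab}T_b+\Lambda_a\quad(a=1,\ldots,l),
\end{equation}
in which $\Lambda_0,\ldots,\Lambda_l$ are negligible. The matrix $M=(M_{ab})$ has the same eigenvalues as $f_*$ on $K_p$. Hence
\begin{equation}\label{eq: powers}
\|M^k\|\leq C(1+k)^l\varrho^k\qquad\mbox{for } k\geq0.
\end{equation}

Let $I$ have length $p$, width at most $r$ and height $n$. Let $s$ be its smallest entry, and write $I=J+s$. For $0\leq k\leq s$ define vectors in $\RR^l$ by
$$v_k:=\bigl(\langle T_a,h_{J+k}\rangle\bigr)_{a=1}^l,\qquad e_k:=\bigl(\Lambda_a(h_{J+k})\bigr)_{a=1}^l.$$
Since $h_{J+k+1}=f^*h_{J+k}$, the equalities (\ref{eq: matrix}) give $v_{k+1}=Mv_k+e_k$. Consequently
\begin{equation}\label{eq: solution}
v_s=M^sv_0+\sum_{k=0}^{s-1}M^{s-1-k}e_k.
\end{equation}

\smallskip
\noindent{\bf Step 3}. {\it Estimating the terms.}

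The sequence $J+k$ has width at most $r$ and height $n-s+k$. By Step 1,
$$|e_k|\leq C(1+n)^N\varrho^{\,n-s+k}.$$
The sequence $J$ contains the entry $0$. Let $J'$ be obtained from $J$ by deleting all zeros. It has width at most $r-1$ and height $n-s$, and $h_J=h^q\wedge h_{J'}$ for some $1\leq q\leq p$. The forms $g_a^*h^q\wedge\beta_a$ are bounded. By $A(r-1,p-q)$,
$$|v_0|\leq C\sum_{a=1}^l\|g_a^*h_{J'}\|_1\leq C(1+n)^N\varrho^{\,n-s}.$$
Substituting these bounds and (\ref{eq: powers}) into (\ref{eq: solution}), and using $\varrho\geq1$, we obtain $|v_s|\leq C(1+n)^N\varrho^n$. Finally, by (\ref{eq: trace}), (\ref{eq: matrix}) and Step 1,
$$\|g^*h_I\|_1\leq C\langle T_0,h_I\rangle\leq C\bigl(|v_s|+|\Lambda_0(h_I)|\bigr)\leq C(1+n)^N\varrho^n.$$
This proves $A(r,p)$. \qed

\section{The Gromov--Yomdin theorem}

Fix a distance $d$ defining the topology of $X$, and set
$$B_n(x,\varepsilon):=\{y\in X\mid d(f^i(x),f^i(y))<\varepsilon\mbox{ for }0\leq i<n\}.$$
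A set $S$ is {\it $(n,\varepsilon)$-separated} if $y\notin B_n(x,\varepsilon)$ for all distinct $x,y\in S$. By definition
$$\htop(f)=\sup_{\varepsilon>0}\ \limsup_{n\to\infty}\frac1n\log s(n,\varepsilon).$$

\subsection{The upper bound}
Put $H_n:=\sum_{i=0}^{n-1}(f^i)^*h$. The following lemma is Gromov's \cite{Gromov1}. We include the proof to show that it needs neither smoothness nor a closed form.

\begin{lemma}\label{le: Lelong}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ with the following property. If $Z$ is an irreducible component of $X$ of dimension $k$, then
$$\int_{Z\cap B_n(x,\varepsilon)}H_n^k\geq c_\varepsilon\qquad\mbox{for all } x\in Z \mbox{ and } n\geq1.$$
\end{lemma}

\noindent{\bf Proof.} We use the charts of Section \ref{se: hermitian}. By compactness there is $0<\delta<1$ such that, for all $a$ and all $x',y'\in U_a$, the conditions $z^a(x')\in B(1)$ and $|z^a(x')-z^a(y')|<\delta$ imply $d(x',y')<\varepsilon$.

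For $0\leq i<n$ choose $a_i$ such that $f^i(x)\in(z^{a_i})^{-1}(B(1))$. Put $U=\bigcap_if^{-i}(U_{a_i})$. The map
$$\Phi:=(z^{a_0},z^{a_1}f,\ldots,z^{a_{n-1}}f^{n-1}):U\to B(3)^n$$
is a closed embedding. Let $B$ be the Euclidean ball of radius $\delta$ centered at $\Phi(x)$. It is contained in $B(2)^n$. Hence on $\Phi^{-1}(B)$ the pull-back of the Euclidean K\"ahler form is at most $H_n$. Moreover $\Phi^{-1}(B)\subset B_n(x,\varepsilon)$.

The set $\Phi(Z\cap U)\cap B$ is a closed analytic subset of $B$ of pure dimension $k$, and it passes through the center. By Lelong's inequality \cite[Chapter III]{Demailly2}, the integral over this set of the $k$-th power of the Euclidean form is at least $(\pi\delta^2)^k$. This bound does not depend on $n$. \qed

\begin{proposition}\label{pr: upper}
There is $N$, and for every $\varepsilon>0$ there is $C_\varepsilon$, such that $s(n,\varepsilon)\leq C_\varepsilon n^N\varrho^n$ for all $n\geq1$.
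\end{proposition}

\noindent{\bf Proof.} If $S$ is $(n,\varepsilon)$-separated, then the sets $B_n(x,\varepsilon/2)$ for $x\in S$ are disjoint. By Lemma \ref{le: Lelong},
$$c_{\varepsilon/2}\,s(n,\varepsilon)\leq\sum_Z\int_ZH_n^{\dim Z},$$
where $Z$ runs over the irreducible components of $X$.

Fix $Z$, of dimension $k$. Since $X$ is of class $\cC$, there is a connected K\"ahler manifold $(W,g)$ over $X$ with $g(W)=Z$. Let $m=\dim W$. Over a connected dense Zariski open subset of the smooth locus of $Z$ the map $g$ is a submersion. As $\omega$ is closed, the integral of $\omega^{m-k}$ over the fibers is there a constant $b>0$. Thus
$$b\int_ZH_n^k=\int_Wg^*H_n^k\wedge\omega^{m-k}.$$
The form $H_n^k$ is a sum of $n^k$ monomials $h_I$ with $|I|<n$. It remains to apply Proposition \ref{pr: growth}. \qed

\subsection{The lower bound}
We use Yomdin's theorem in its local form.

\begin{theorem}[Yomdin \cite{Yomdin}; see also \cite{Gromov2}]\label{th: Yomdin}
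Let $F$ be a $C^\infty$ self-map of a compact Riemannian manifold $Y$, and let $\sigma$ be a $C^\infty$ singular $k$-simplex in $Y$. For every $\delta>0$ there are $\varepsilon>0$ and $C$ with the following property. For all $y\in Y$ and $n\geq0$, the restriction of $F^n\sigma$ to the set
$$\{t\mid d_Y(F^i\sigma(t),F^i(y))<\varepsilon\mbox{ for }0\leq i\leq n\}$$
has $k$-dimensional volume, counted with multiplicity, at most $Ce^{\delta n}$.
\end{theorem}

\begin{proposition}\label{pr: lower}
$\log\rho(f)\leq\htop(f)$.
\end{proposition}

\noindent{\bf Proof.} The functions $\chi(z^a)$ and $\chi(z^a)z^a$, extended by zero, define a topological embedding $\iota:X\to\RR^q$. Where $\chi(z^a)>0$, the chart $z^a$ is a smooth function of $\iota$. So every smooth function on $X$ is locally a smooth function of $\iota$. Using a partition of unity we find a compactly supported $C^\infty$ map $F:\RR^q\to\RR^q$ with $F\iota=\iota f$. We regard $F$ as a self-map of the sphere $Y=\RR^q\cup\{\infty\}$, identify $X$ with $\iota(X)$, and take for $d$ the distance induced from $Y$.

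Let $z\in H_k(X)$ and $a\in H^k(X)$. Since $X$ is compact and triangulable, it is a retract of an open neighborhood in $Y$. Hence $a$ is represented by a closed form $\eta$ on that neighborhood. By Lemma \ref{le: descent}(2), $z$ is represented by a cycle $\sum c_j\sigma_j$, where the $\sigma_j$ are $C^\infty$ simplices in $Y$ with images in $X$. The form $\eta$ is bounded on $X$, so
$$|\langle a,f^n_*z\rangle|\leq C\sum_j\vol(F^n\sigma_j).$$

Given $\delta>0$, choose $\varepsilon$ as in Theorem \ref{th: Yomdin} for all $\sigma_j$ at once. The sets $B_{n+1}(x,\varepsilon)$, with $x$ in a maximal $(n+1,\varepsilon)$-separated set, cover $X$. Therefore
$$|\langle a,f^n_*z\rangle|\leq C\,s(n+1,\varepsilon)\,e^{\delta n}.$$
Thus every matrix coefficient of $f_*^n$ has exponential growth rate at most $\htop(f)+\delta$. Since $\delta$ is arbitrary, the proposition follows. \qed

\subsection{Proof of Theorem \ref{th: main}}
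By Propositions \ref{pr: upper} and \ref{pr: lower},
$$\htop(f)\leq\log\varrho\leq\log\rho(f)\leq\htop(f).$$
This proves (1) and shows that $\varrho=\rho(f)$. Then (2) is Proposition \ref{pr: upper}. Finally, $\varrho$ is by definition attained on a subspace $K_p\subset H_{2p}(X)$, which gives (3). \qed

\section{Consequences. Comparison with K\"ahler models}

\subsection{Consequences}

\begin{corollary}
Let $X$ be a compact complex space of class $\cC$.
\begin{enumerate}
\item Homotopic holomorphic self-maps of $X$ have the same entropy.
\item The numbers $e^{\htop(f)}$, where $f$ runs over the holomorphic self-maps of $X$, are algebraic integers. Only finitely many of them lie below any given bound.
\item If $\htop(f)=0$, then $s(n,\varepsilon)$ grows at most polynomially in $n$, with an exponent independent of $\varepsilon$. This applies to every $f$ homotopic to the identity.
\end{enumerate}
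\end{corollary}

\noindent{\bf Proof.} Statements (1) and (3) are immediate from Theorem \ref{th: main}. The characteristic polynomial of $f_*$ is monic, has integer coefficients, and its degree depends only on $X$. A bound on its roots bounds its coefficients. Moreover $\rho(f)^2=\mu\bar\mu$ for some root $\mu$. This gives (2). \qed

\smallskip
The next statement does not mention entropy. Note that in its setting the maps on homology need be neither injective nor surjective.

\begin{corollary}
Let $f$ be a holomorphic self-map of a compact space $X$ of class $\cC$.
\begin{enumerate}
\item If $Z\subset X$ is a nonempty closed analytic subset with $f(Z)\subset Z$, then $\rho(f|_Z)\leq\rho(f)$.
\item If $\pi:X\to X'$ is a surjective holomorphic map, and $f'$ is a holomorphic self-map of $X'$ with $f'\pi=\pi f$, then $\rho(f')\leq\rho(f)$.
\end{enumerate}
\end{corollary}

\noindent{\bf Proof.} The spaces $Z$ and $X'$ are of class $\cC$. Entropy does not increase on passing to a closed invariant subset or to a factor. \qed

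\begin{remark}
For proper schemes over finite fields, an $\ell$-adic analogue of Theorem \ref{th: main}(3) was obtained by Shuddhodan \cite{Shuddhodan} by arithmetic methods.
\end{remark}

\subsection{Comparison with K\"ahler models}\label{se: comparison}
Let $X$ be irreducible and $f$ surjective. A natural approach to Theorem \ref{th: main} is to choose a K\"ahler modification $\tilde X\to X$ and study the meromorphic lift $\tilde f$. The volume growth of $\tilde f$ is measured by its dynamical degrees $d_p(\tilde f)$ (see \cite{DS1}). Two difficulties arise. The lift need not be holomorphic. Even if it is, one still has to show that the dominant eigenvalue on $H_*(\tilde X)$ survives in $H_*(X)$. Example \ref{ex: pinched} shows that it need not survive in every degree.

In our proof the K\"ahler manifolds serve only as sources of maps to $X$. The iterates of $f$ act on $X$ itself, and the error terms involve only finitely many fixed blow-ups. This is why no assumption on $f$ is needed. On the other hand, the method says nothing about pull-backs of forms which are defined only on $\tilde X$. In particular we do not prove that $\rho(f)$ equals $\max_pd_p(\tilde f)$.

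\begin{thebibliography}{99}

\bibitem{Bakhtary} P. Bakhtary, {\it Canonical projectivization of algebraic varieties}, arXiv:2611.04314.

\bibitem{BS} E. Bedford and J. Smillie, {\it Polynomial diffeomorphisms of $\CC^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. {\bf 103} (1991), 69--99.

\bibitem{BM} E. Bierstone and P. Milman, {\it Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. {\bf 128} (1997), 207--302.

\bibitem{Deligne} P. Deligne, {\it Th\'eorie de Hodge, III}, Publ. Math. IH\'ES {\bf 44} (1974), 5--77.

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, {\it Real homotopy theory of K\"ahler manifolds}, Invent. Math. {\bf 29} (1975), 245--274.

\bibitem{Demailly1} J.-P. Demailly, {\it Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France {\bf 19} (1985).

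\bibitem{Demailly2} J.-P. Demailly, {\it Complex analytic and differential geometry}, online book, Institut Fourier.

\bibitem{DS1} T.-C. Dinh and N. Sibony, {\it Regularization of currents and entropy}, Ann. Sci. \'Ecole Norm. Sup. {\bf 37} (2004), 959--971.

\bibitem{DS2} T.-C. Dinh and N. Sibony, {\it Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. {\bf 161} (2005), 1637--1644.

\bibitem{Friedland} S. Friedland, {\it Entropy of polynomial and rational maps}, Ann. of Math. {\bf 133} (1991), 359--368.

\bibitem{Fujiki1} A. Fujiki, {\it Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS {\bf 14} (1978), 1--52.

\bibitem{Fujiki2} A. Fujiki, {\it Duality of mixed Hodge structures of algebraic varieties}, Publ. RIMS {\bf 16} (1980), 635--667.

\bibitem{GS} H. Gillet and C. Soul\'e, {\it Arithmetic intersection theory}, Publ. Math. IH\'ES {\bf 72} (1990), 93--174.

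\bibitem{Gromov1} M. Gromov, {\it On the entropy of holomorphic maps}, Enseign. Math. {\bf 49} (2003), 217--235 (manuscript of 1977).

\bibitem{Gromov2} M. Gromov, {\it Entropy, homology and semialgebraic geometry}, S\'eminaire Bourbaki, Ast\'erisque {\bf 145--146} (1987), 225--240.

\bibitem{Guedj} V. Guedj, {\it Entropie topologique des applications m\'eromorphes}, Ergodic Theory Dynam. Systems {\bf 25} (2005), 1847--1855.

\bibitem{Hironaka} H. Hironaka, {\it Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. {\bf 79} (1964), 109--326.

\bibitem{JM} J. Jia and S. Meng, {\it Equivariant K\"ahler model for Fujiki's class}, J. Geom. Anal. {\bf 34} (2024).

\bibitem{Shuddhodan} K. V. Shuddhodan, {\it Constraints on the cohomological correspondence associated to a self map}, Compos. Math. {\bf 155} (2019), 1047--1056.

\bibitem{Voisin} C. Voisin, {\it Hodge theory and complex algebraic geometry, I}, Cambridge University Press, 2002.

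\bibitem{Vu} D.-V. Vu, {\it Equilibrium measures of meromorphic self-maps on non-K\"ahler manifolds}, Trans. Amer. Math. Soc. {\bf 373} (2020), 2229--2250.

\bibitem{Yomdin} Y. Yomdin, {\it Volume growth and entropy}, Israel J. Math. {\bf 57} (1987), 285--300.

\end{thebibliography}

\end{document}
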